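\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\D{{\mathbb D}}
\def\S{{\mathbb S^1}}
\def\p{\partial}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\dev{\operatorname{dev}}
\def\jb#1{\langle #1\rangle}
\def\tn#1{|\!|\!|#1|\!|\!|}
\def\cR{{\mathcal R}}
\def\cK{{\mathcal K}}
\def\cE{{\mathcal E}}

\title[Blow-up for Hele-Shaw flow with suction]{Logarithmic curvature blow-up for solutions of the Hele-Shaw flow with suction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the breakdown of planar Hele-Shaw flows with surface tension $\sigma$ and a point sink of strength $Q$. Computations have suggested that the boundary runs into the sink and forms a corner. We prove that, for every $\sigma,Q>0$, the boundary reaches the sink in finite time \emph{without} a corner. This holds for nearly circular domains whose center of mass is near, but not at, the sink, and for domains of any shape when the sink is near the boundary. The velocity stays bounded, and the curvature blows up according to the law $\sigma\kappa=\frac Q\pi\log|z|+O(1)$. For all other off-center data we show that the same singularity occurs, unless the boundary loses the chord-arc property or the flux through its advancing part becomes unbounded.
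\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}
\subsection{The problem statement}
We determine the singularity that ends a Hele-Shaw flow with surface tension when fluid is withdrawn through a point. Let $\Omega(t)\subset\mathbb C$ contain the origin and be bounded by a smooth Jordan curve $\Gamma(t)$. The suction problem is
\begin{subequations}\label{HS}
\begin{alignat}{2}
\Delta p&=Q\delta\qquad&&\text{in }\Omega(t),\\
p&=\sigma\kappa&&\text{on }\Gamma(t),\\
V&=-\p_np\qquad&&\text{on }\Gamma(t),\\
\Omega(0)&=\Omega_0.
\end{alignat}
\end{subequations}
Here $Q,\sigma>0$ are constants, $\delta$ is the unit mass at the origin, $\kappa$ is the curvature (positive for a disc), $n$ is the outer normal, and $V$ is the normal velocity. Each smooth $\Omega_0$ gives a unique smooth solution on a maximal interval $[0,T)$; see Lemma \ref{lem:local}. We write $d(t)=\dist(0,\Gamma(t))$.

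Green's formula gives $\int_\Gamma V\,ds=-Q$ and $\int_\Gamma zV\,ds=-\sigma\int_\Gamma\kappa n\,ds=0$. The area and the center of mass $c(t)$ are therefore known in advance:
\begin{equation}\label{cons}
|\Omega(t)|=|\Omega_0|-Qt\equiv\pi R(t)^2,\qquad c(t)=\frac{c_0R_0^2}{R(t)^2},
\end{equation}
where $R_0=R(0)$ and $c_0=c(0)$. In particular $T\le T_e\equiv|\Omega_0|/Q$. A disc centered at the sink is drained completely. If $c_0\neq0$, however, the center of mass runs away from the sink while the area shrinks. This raises two questions:
\begin{enumerate}
\item Does the boundary stay smooth until it reaches the sink?
\item If so, which singularity forms there? In particular, is it a corner?
\end{enumerate}

\subsection{Some earlier results}
For $Q=0$, stability of the disc was proved by Constantin \& Pugh \cite{CP}; see also Chen \cite{Chen} and Escher \& Simonett \cite{ES}. For injection, global existence near expanding discs is due to Vondenhoff \cite{Vo} and, with time-dependent rates and decay estimates, to Cheng, Coutand \& Shkoller \cite{CCS}. Agrawal \& Patel \cite{AP} have constructed self-similar solutions, without a sink, that start from a corner.

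For suction, Tian \cite{Tian} deduced from \eqref{cons} that, when $c_0\ne0$, the solution either breaks down before $T_e$ or becomes unbounded. His argument does not identify the breakdown. Vondenhoff \cite{Vo} proved complete extraction for nearly circular domains with $c_0=0$ and slow suction.

The breakdown itself has been studied numerically, by Kelly \& Hinch \cite{KH}, Nie \& Tian \cite{NT}, and Ceniceros, Hou \& Si \cite{CHS}. In their computations with small $\sigma$, the flow continues until the boundary touches the sink. A finger turns into a wedge whose apex arrives at the sink, so that the final curve appears to have a corner. Cummings \& King \cite{CK} modeled this by wedge solutions with $\sigma=0$. We know of no earlier proof, for any $\sigma>0$, that a solution of \eqref{HS} stays smooth until it meets the sink, and of no rigorous description of the resulting singularity.

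\subsection{Statement of the main results}
We adapt the two-level scheme of \cite{CCS}. There a weak norm is controlled by Duhamel's formula in Fourier variables, the undamped modes are recovered from the area and the center of mass, and a strong norm is controlled by energy estimates. That scheme keeps the source far from the boundary. Two observations allow us to run it up to contact.

First, in conformal coordinates the sink acts on the boundary through a Poisson kernel, whose Fourier coefficients are bounded by $1$ wherever the sink is. We choose a weak norm that needs nothing more. Second, the curvature is unbounded, so we perform the energy estimate on the curvature minus an explicit logarithm. This logarithm is the pressure that the sink would produce on a rigid wall.

Norms given by suprema of Fourier coefficients come from the Navier--Stokes theory \cite{LS,CaK}, where they also serve to handle singular forces. Conformal maps and Fourier algebras were used for Hele-Shaw flow in \cite{CP}, and energy estimates for the curvature in \cite{Chen}.

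\begin{definition}\label{def}
A solution \emph{ends in a logarithmic contact} if $T<T_e$ and the following hold.
\begin{enumerate}
\item As $t\to T$, suitable parametrizations of $\Gamma(t)$ converge in $C^{1,\alpha}$, for all $\alpha<1$, to an embedded regular curve $\Gamma(T)$ through the origin, and $V$ converges uniformly.
\item There is a constant $C$ such that
\begin{equation}\label{law}
\Big|\sigma\kappa(z,t)-\frac Q\pi\log|z|\Big|\le C\qquad\forall\,z\in\Gamma(t),\ 0\le t<T.
\end{equation}
\end{enumerate}
\end{definition}

In this case $\min\kappa=\frac{Q}{\pi\sigma}\log d(t)+O(1)\to-\infty$. Integrating \eqref{law} twice shows that, after a rotation, the final domain lies locally below a graph
\[
x_2=\frac{Q}{2\pi\sigma}\,x_1^2\log\frac1{|x_1|}+O(x_1^2).
\]

Let $\Omega$ have area $\pi R^2$ and center of mass $c\in\Omega$. Write the conformal map $f$ from the unit disc $\D$ onto $\Omega$, with $f(0)=c$ and $f'(0)>0$, as $f=c+R(\zeta+h)$. We measure the deviation of $\Omega$ from a disc by $\dev(\Omega)=\|h\|_{H^7(\S)}$.

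\begin{theorem}[Breakdown for slow suction]\label{thm1}
For each $\gamma_*\in(0,1)$ there is $\epsilon_0>0$ with the following property. Suppose that $|c_0|\le\gamma_*R_0$ and $\epsilon\equiv\dev(\Omega_0)+QR_0/\sigma\le\epsilon_0$.
\begin{enumerate}
\item If $c_0=0$, then $T=T_e$.
\item If $c_0\ne0$, the solution ends in a logarithmic contact, and
\begin{gather}
|\Omega(T)|=\pi\big(|c_0|R_0^2\big)^{2/3}\big(1+O(QR(T)/\sigma)\big),\label{area}\\
\lim_{t\to T}\frac{d(t)}{T-t}=\frac{3Q}{2\pi R(T)}\big(1+O(\epsilon)\big).\label{speed}
\end{gather}
In particular, $\min\kappa=\frac Q{\pi\sigma}\log(T-t)+O(1)$ as $t\to T$.
\end{enumerate}
The constants in \eqref{area} and \eqref{speed} depend only on $\gamma_*$.
\end{theorem}

\begin{theorem}[Breakdown for any suction rate]\label{thm2}
Given $Q,\sigma,R_0>0$, there is $\epsilon_1>0$ such that the following holds whenever $\dev(\Omega_0)+|c_0|/R_0\le\epsilon_1$. If $c_0=0$, then $T=T_e$. Otherwise the solution ends in a logarithmic contact, $d(t)/(T-t)$ has a positive limit, and
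\[
|\Omega(T)|=\pi\big(|c_0|R_0^2\big)^{2/3}\big(1+O(|c_0|^{1/3})\big).
\]
\end{theorem}

\begin{theorem}[Breakdown for any shape]\label{thm3}
Let $\Omega$ be a smooth Jordan domain, and let $Q,\sigma>0$. There is $d_*>0$ such that, if $\Omega_0\ni0$ is a translate of $\Omega$ with $d_0\equiv d(0)\le d_*$, then the solution ends in a logarithmic contact at time
\[
T=\sqrt\sigma\,\Big(\frac{2\pi d_0}{\varkappa Q}\Big)^{3/2}\big(1+O(d_0^{1/4})\big),\qquad\varkappa=3\int_0^\infty e^{-x^3}dx.
\]
\end{theorem}

A Jordan curve is \emph{$K$-chord-arc} if the shorter arc between any two of its points is at most $K$ times as long as the chord. This condition allows corners of every angle in $(0,2\pi)$. We set $V_+=\max(V,0)$.

\begin{theorem}[Absence of corners for general data]\label{thm4}
Let $Q,\sigma>0$, and let $\Omega_0$ be any smooth Jordan domain with $c_0\neq0$. Suppose that the curves $\Gamma(t)$, $t<T$, are $K$-chord-arc for some fixed $K$.
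\begin{enumerate}
\item If $\sup_{t<T}\int_{\Gamma(t)}V_+\,ds<\infty$, the solution ends in a logarithmic contact.
\item If only $\liminf_{t\to T}\int_{\Gamma(t)}V_+\,ds<\infty$, then $\Gamma(t_j)$ converges in $C^{1,\alpha}$, for all $\alpha<1$, to an embedded regular curve along some sequence $t_j\to T$.
\end{enumerate}
\end{theorem}

\begin{remark}
Parts {\rm(1)} of Theorem \ref{thm1} and of Theorem \ref{thm2} are of the kind treated in \cite{Vo}, and are included to complete the dichotomy. The new content is the off-center case. Near a centered disc, for every $Q$ and $\sigma$, it shows that Tian's breakdown is always a logarithmic contact, and it gives the amount of fluid left behind.
\end{remark}

\begin{remark}
Consider a chord-arc boundary that stays regular away from the sink and recedes near it, as a wedge drawn into the sink would. Then $V_+$ is bounded, and Theorem \ref{thm4} excludes a corner of any angle, however small $\sigma>0$ is. This is compatible with a wedge appearing in the limit $\sigma\to0$. The computations in \cite{NT,CHS} take a fixed eccentricity and small $\sigma$. We have not verified the hypotheses of Theorem \ref{thm4} in that regime, and there our result is conditional.
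\end{remark}

\subsection{Outline}
Section \ref{sec:conf} moves the problem to the disc and introduces the renormalized curvature $m$. Section \ref{sec:norm} defines the norms and the basic assumption, and Section \ref{sec:apriori} collects the a priori estimates. The weak norm is bounded in Section \ref{sec:decay} for nearly circular domains, and in Section \ref{sec:short} for arbitrary domains on a short time interval. In Section \ref{sec:energy}, an energy estimate for $m$ shows that a bound for the weak norm forces a logarithmic contact. The theorems are proved in Section \ref{sec:proofs}.

\section{The conformal formulation}\label{sec:conf}
Replacing $t$ by $\sigma t$ and $p$ by $p/\sigma$, we assume from now on that $\sigma=1$. We put $\mu=Q/(2\pi\sigma)$, so that $R\dot R=-\mu$.

On $\S$ we write $\zeta=e^{i\theta}$ and $\phi=\sum_k\hat\phi(k)\zeta^k$, and $\Lambda$ is the Fourier multiplier $|k|$. For real $\phi$, the holomorphic function
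\[
S\phi=\hat\phi(0)+2\sum_{k\ge1}\hat\phi(k)\zeta^k
\]
has real part $\phi$ on $\S$. Primes denote derivatives in $\zeta$.

\subsection{The equation for the conformal map}
Choose a smooth curve of base points $\xi(t)\in\Omega(t)$. Let $f(\cdot,t):\D\to\Omega(t)$ be conformal, with $f(0,t)=\xi(t)$ and $f'(0,t)>0$. Define $a(t)\in\D$ by $f(a,t)=0$, and on $\S$ set
\[
u=\log|f'|,\qquad b=e^{-u},\qquad v=V/b.
\]
Then $f'=\exp Su$, $V\,ds=v\,d\theta$, and
\begin{equation}\label{kappa}
\kappa=b(1+\Lambda u).
\end{equation}
The function $p\circ f$ is the harmonic extension of $\kappa$ plus $\mu\log|(\zeta-a)/(1-\bar a\zeta)|$. Hence
\begin{equation}\label{v}
v=-\Lambda\kappa-\mu P_a,\qquad P_a=1+2\Re\sum_{k\ge1}\bar a^k\zeta^k>0.
\end{equation}

The function $\Phi=f_t/(\zeta f')$ is holomorphic apart from a simple pole at $0$, and $\Re\Phi=b^2v$ on $\S$. Taking the normalization of $f$ into account, we obtain the Polubarinova--Galin equation in the form
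\begin{equation}\label{PG}
f_t=\zeta f'\Phi,\qquad\Phi=S(b^2v)+\frac\beta\zeta-\bar\beta\zeta+i\omega,
\end{equation}
where $\beta=\dot\xi/f'(0)$ and $\omega=-\Im\big(\beta f''(0)/f'(0)\big)$. Differentiating $f(a,t)=0$ and applying the maximum principle to $\zeta\Phi$ gives
\begin{equation}\label{adot}
|\dot a|\le\max_{\S}|\Phi|.
\end{equation}

\subsection{The renormalized curvature}
With $\psi=\Im\Phi$, equation \eqref{PG} reads $f_t=Vn+\psi f_\theta$ on $\S$. The curvature of a curve moving in this way satisfies $\kappa_t=-V_{ss}-\kappa^2V+\psi\kappa_\theta$, where $\p_s=b\,\p_\theta$. We define
\begin{equation}\label{m}
m=\kappa-2\mu\ell_a,\qquad\ell_a=\log|1-\bar a\zeta|=-\Re\sum_{k\ge1}\frac{\bar a^k\zeta^k}k .
\end{equation}
Since $2\Lambda\ell_a=1-P_a$, the singular kernel drops out of \eqref{v}:
\begin{equation}\label{vm}
v=-\Lambda m-\mu.
\end{equation}
The evolution of $m$ is given by
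\begin{equation}\label{meq0}
m_t=-b\big(b(bv)_\theta\big)_\theta-\kappa^2bv+\psi\kappa_\theta-2\mu\,\p_t\ell_a.
\end{equation}
By \eqref{vm} we have $v_{\theta\theta}=\Lambda^3m$, so that
\begin{equation}\label{meq}
\begin{gathered}
m_t+b^3\Lambda^3m=\cR,\\
\cR=-3b^2b_\theta v_\theta-(b^2b_{\theta\theta}+bb_\theta^2+\kappa^2b)v+\psi\kappa_\theta-2\mu\,\p_t\ell_a.
\end{gathered}
\end{equation}

\subsection{Local solutions}
\begin{lemma}\label{lem:local}
Problem \eqref{HS} has a unique maximal smooth solution. Take the base point $\xi=0$. For $r\ge13/4$, the lifespan $T$ is lower semicontinuous with respect to $u(0)\in H^r$, and $u(t)\in H^r$ depends continuously on $u(0)$ for $t<T$. Moreover, the maps $f(\cdot,t)$ cannot be both uniformly bi-Lipschitz and bounded in $H^{13/3}(\S)$ as $t\to T$.
\end{lemma}

\begin{proof}
For $\xi=0$ we have $a=\beta=\omega=0$, and \eqref{PG} is equivalent to
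\[
u_t=(1+\Lambda)g+\Re\big(\zeta(Su)'Sg\big),\qquad g=-b^2\big(\Lambda(b+b\Lambda u)+\mu\big).
\]
For $s>1/2$, the inequality $||k|-|l||\le|k-l|$ gives $\|[\Lambda,\phi]\chi\|_{H^s}\le C\|\phi\|_{H^{s+1}}\|\chi\|_{H^s}$. The equation therefore has the form $u_t+b^3\Lambda^3u=N(u)$, where $N:H^{s+2}\to H^s$ is smooth. For $s\ge1$ and $u\in H^{s+2}$, the elliptic operator $-b^3\Lambda^3$, with domain $H^{s+3}$, generates an analytic semigroup on $H^s$.

Let $O$ be the open set of $u\in H^{s+17/8}$ for which $f$ is injective on $\overline\D$. We apply Amann's theorem \cite{Am}, as stated in \cite[Theorem 1.1]{MW}, with $E_0=H^s$, $E_1=H^{s+3}$ and $N:O\to H^{s+1/8}$. It says that the equation generates a continuous local semiflow on $O\cap H^{s+9/4}$, that orbits are continuous in $H^{s+3}$ for $t>0$, and that relatively compact orbits are global.

Raising $s$ in steps of $1/2$ shows that solutions with smooth data are smooth, with a lifespan independent of $s$. Finally, the two bounds in the last assertion would make the orbit relatively compact in $O\cap H^{13/4}$. This is impossible, because $T\le T_e$.
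\end{proof}

\section{The norms and the basic assumption}\label{sec:norm}
With $\jb k=1+|k|$, we define
\[
\|\phi\|_{X^s}=\sup_{k\in\mathbb Z}\jb k^s|\hat\phi(k)|.
\]
Then $X^s\subset H^r$ for $r<s-\frac12$, the operator $S$ is bounded on $X^s$ and $H^s$, and
\begin{equation}\label{Pa}
\|P_a\|_{X^0}=1,\qquad\|\ell_a\|_{X^1}\le1,\qquad\|\p_t\ell_a\|_{X^0}\le|\dot a|\qquad\forall\,a\in\D.
\end{equation}

The \emph{basic assumption} is that, for some base points $\xi(t)$, some $t_0<T$ and some $K$,
\begin{equation}\label{basic}
\|u\|_{X^2}+|\dot\xi|\le K,\qquad|f(\zeta_1,t)-f(\zeta_2,t)|\ge K^{-1}|\zeta_1-\zeta_2|
\end{equation}
for all $t\in[t_0,T)$ and $\zeta_1,\zeta_2\in\overline\D$. It involves neither smallness nor the position of the sink. We will verify it separately in the setting of each theorem.

For nearly circular domains we take $\xi=c(t)$ and write
\[
f=c+RF,\qquad F=\zeta+h,\qquad h=\sum_{k\ge1}h_k\zeta^k,\quad h_1\in\mathbb R.
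\]
We also use the quantities
\begin{equation}\label{scaled}
q=\mu R,\qquad\gamma=\frac cR=\frac{c_0R_0^2}{R^3},\qquad\tau=\int_0^t\frac{ds}{R(s)^3}=\frac1q-\frac1{q_0},
\end{equation}
where $q_0=q(0)$. With $\epsilon$ as in Theorem \ref{thm1}, the total norm is
\begin{equation}\label{total}
\tn h_t=\sup_{[0,t]}\frac{\|h\|_{X^3}}{W},\qquad W=\epsilon e^{-\tau}+q|\gamma|^2.
\end{equation}
The first term of $W$ accounts for the decay of the initial shape. The second accounts for the deformation caused by the sink.

\section{A priori estimates}\label{sec:apriori}
\subsection{Estimates of products}
We use the inequalities
\begin{subequations}\label{prod}
\begin{align}
\|\phi\chi\|_{X^0}&\le C\|\phi\|_{L^2}\|\chi\|_{L^2},\label{prod1}\\
\|\phi\chi\|_{X^s}&\le C\|\phi\|_{H^1}\|\chi\|_{X^s}\qquad(s=0,1),\label{prod2}\\
\|\phi\chi\|_{X^s}&\le C\|\phi\|_{X^2}\|\chi\|_{X^s}\qquad(s=0,1,2).\label{prod3}
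\end{align}
\end{subequations}
The first is the Cauchy--Schwarz inequality. The second follows for $s=0$ from $\sum|\hat\phi(k)|\le C\|\phi\|_{H^1}$, and then for $s=1$ from the product rule, \eqref{prod1} and $X^1\subset L^2$. The third follows from $X^2\subset H^1$ and $\sum_l\jb l^{-2}\jb{k-l}^{-2}\le C\jb k^{-2}$. In particular, $X^2$ is a Banach algebra.

\subsection{Estimates of $\Phi$ and $\cR$}
\begin{lemma}\label{lem:R}
Under assumption \eqref{basic}, with $C=C(K,\mu)$,
\[
\|b\|_{X^2}+\|\kappa\|_{X^1}+\|m\|_{L^2}\le C,\qquad\|\Phi\|_{H^1}+\|\cR\|_{X^0}\le C(1+\|m\|_{H^2}).
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{kappa}, \eqref{Pa} and \eqref{prod3}. Since $f'(0)=e^{\hat u(0)}$ and $f''(0)/f'(0)=2\hat u(1)$, both $\beta$ and $\omega$ are bounded. Hence $\|\Phi\|_{H^1}\le C(1+\|v\|_{H^1})$, and $\|v\|_{H^1}\le C(1+\|m\|_{H^2})$ by \eqref{vm}.

In \eqref{meq}, we estimate $b^2b_\theta v_\theta$, $bb_\theta^2v$ and $\kappa^2bv$ by \eqref{prod1}. We estimate $b^2b_{\theta\theta}v$ and $\psi\kappa_\theta$ by \eqref{prod2}, since $b_{\theta\theta}$ and $\kappa_\theta$ are bounded in $X^0$. The last term is controlled by \eqref{adot} and \eqref{Pa}.
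\end{proof}

\subsection{An elliptic estimate on chord-arc domains}
We recall two classical properties of a $K$-chord-arc curve $\Gamma=\p\Omega$; see \cite{JK} and \cite[Chapters 5 and 7]{Pom}.
\begin{itemize}
\item[(F1)] If $z\in\Gamma$ and $0<r\le\diam\Gamma$, then each side of $\Gamma$ contains a disc of radius $r/C(K)$ lying in $B(z,r)$.
\item[(F2)] (Lavrentiev) If $f:\D\to\Omega$ is conformal and $\dist(f(0),\Gamma)\ge\lambda\diam\Gamma$, then $\|f'\|_{L^{p_0}(\S)}\le C\diam\Gamma$, where $p_0>1$ and $C$ depend only on $K$ and $\lambda$.
\end{itemize}
By (F1), the length $L$ of $\Gamma$, its diameter and $|\Omega|^{1/2}$ are comparable.

\begin{lemma}\label{lem:ell}
Suppose that, at some time, $\Gamma$ is $K$-chord-arc, $|\Omega|\le K$, $\dist(\xi,\Gamma)\ge1/K$ and $\int_\Gamma V_+\,ds\le K$. Then $\|u\|_{X^2}$ and the bi-Lipschitz constant of $f$ are bounded in terms of $K$ and $\mu$.
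\end{lemma}

\begin{proof}
Since $\int V\,ds=-2\pi\mu$, we have $\int|v|\,d\theta\le2K+2\pi\mu$. By \eqref{v}, $\kappa-\hat\kappa(0)$ is bounded in $X^1$. By the Hausdorff--Young inequality, it is then bounded in every $L^p$ with $p<\infty$. The length $L=\int e^ud\theta$ is bounded above and below, and $\int\kappa e^ud\theta=2\pi$. Hence (F2) and H\"older's inequality bound $\hat\kappa(0)$.

It follows that $\Lambda u=\kappa e^u-1$ is bounded in $L^{p_1}$ for some $p_1\in(1,2)$. A second use of the Hausdorff--Young inequality bounds $\sum_{k\neq0}|\hat u(k)|$. Together with $\int e^ud\theta=L$, this bounds $u$ in $L^\infty$. Then $\Lambda u$ is bounded in $L^2$ and $e^u$ in $H^1$. By \eqref{prod2}, $\kappa e^u$ is bounded in $X^1$, so that $u$ is bounded in $X^2$.

The quotient $(f(\zeta_1)-f(\zeta_2))/(\zeta_1-\zeta_2)$ is holomorphic in $\D^2$, and is continuous and nonzero on $\overline\D{}^2$. Its modulus therefore attains its extreme values on $\S\times\S$. There it is bounded above and below, by the bound for $u$ and the chord-arc condition.
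\end{proof}

\subsection{A linear parabolic estimate}
For $0<t\le1$, put $\nu_l(t)=\min(t,\jb l^{-3})$. Splitting at $\jb l=t^{-1/3}$ gives
\begin{equation}\label{nu}
\sum_l\nu_l\le Ct^{2/3},\qquad\sum_l\jb l\nu_l+\sup_l\jb l^2\nu_l+\sum_l\jb l^4\nu_l^2\le Ct^{1/3}.
\end{equation}
Given a smooth function $B>0$ on $\S$, we use the classical frozen-coefficient parametrix
\[
\cK G(\theta,t)=\sum_le^{il\theta}\int_0^te^{-(t-s)B(\theta)|l|^3}\hat G(l,s)\,ds.
\]

\begin{lemma}\label{lem:lin}
There are $t_B\in(0,1]$ and $C$, depending only on $B$, with the following property. Let $t\le t_B$, and let $y$ be a smooth solution of $y_t+B\Lambda^3y=G$ on $[0,t]$ with $y(0)=0$. Then, with $M=\sup_{[0,t]}\|G\|_{X^0}$,
\[
\|y(t)\|_{X^3}+\|y_t(t)\|_{X^0}\le CM,\qquad|\cK G|\le Ct^{2/3}M,\qquad|y-\cK G|\le CtM.
\]
\end{lemma}

\begin{proof}
Let $e_l(j,s)$ be the $j$-th Fourier coefficient of $e^{-sB(\theta)|l|^3}$. Integration by parts gives $|e_l(j,s)|\le C\jb j^{-6}e^{-s|l|^3/C}$, and hence
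\[
\int_0^t|e_l(j,s)|\,ds\le C\jb j^{-6}\nu_l(t).
\]
Thus $\|\cK G\|_{X^3}\le CM$, and $|\cK G|\le Ct^{2/3}M$ by \eqref{nu}. Moreover, $(\p_t+B\Lambda^3)\cK G=G+\cE G$, where
\[
\cE G=B\sum_{j,l}\big(|l+j|^3-|l|^3\big)e^{i(l+j)\theta}\int_0^te_l(j,t-s)\hat G(l,s)\,ds.
\]
Since $\big||l+j|^3-|l|^3\big|\le C\jb l^2\jb j^3$, we obtain $\|\cE G\|_{X^0}\le Ct^{1/3}M$.

For small $t_B$, the function $G_1=(I+\cE)^{-1}G$ is defined by a Neumann series. Its norm is at most $2M$, and the norm of $G_1-G$ is at most $Ct^{1/3}M$. The difference $y-\cK G_1$ is bounded in $X^3\subset H^{3/2}$ and solves the homogeneous problem. Testing with $B^{-1}(y-\cK G_1)$ shows that it vanishes. The estimates follow, with the bound for $y_t$ coming from the equation.
\end{proof}

\section{Estimates of $\|h\|_{X^3}$ for nearly circular domains}\label{sec:decay}
In this section the hypotheses of Theorem \ref{thm1} are in force, and constants depend only on $\gamma_*$. Let $\eta=\|h\|_{X^3}$. We first work on a time interval on which $c(t)\in\Omega(t)$ and $\eta\le\eta_0$. Here $\eta_0$ is a small absolute constant, chosen so that in particular $|h'|\le\frac12$ on $\overline\D$. Since $F(0)=0$ and $F(a)=-\gamma$, we have
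\begin{equation}\label{agamma}
|a|\le2|\gamma|\le3,\qquad W\le2\epsilon.
\end{equation}

\subsection{The equations for the Fourier coefficients}
Put $\tilde b=Rb=1/|F'|$ and $\tilde\kappa=R\kappa$. Equation \eqref{PG} becomes
\begin{equation}\label{Feq}
F_\tau=qF-2q\gamma+\zeta F'\Big[-S\big(\tilde b^2(\Lambda\tilde\kappa+qP_a)\big)+\frac{\tilde\beta}\zeta-\overline{\tilde\beta}\zeta+i\tilde\omega\Big],
\end{equation}
where $\tilde\beta=2q\gamma/F'(0)=O(q)$ and $\tilde\omega=R^3\omega=O(q\eta)$. By \eqref{prod3},
\begin{equation}\label{expand}
\|\tilde b-1+\Re h'\|_{X^2}+\|\tilde\kappa-1-(\Lambda-1)\Re h'\|_{X^1}\le C\eta^2.
\end{equation}
The bracket in \eqref{Feq} is therefore $O(\eta+q)$ in $X^0$. Up to an error $O(\eta^2+q\eta)$ in $X^0$, it equals
\[
-\Lambda(\Lambda-1)h'-qSP_a+\tilde\beta/\zeta-\overline{\tilde\beta}\zeta .
\]
Taking the coefficient of $\zeta^k$ in \eqref{Feq}, we find for $k\ge3$ that
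\begin{equation}\label{hk}
\frac{dh_k}{d\tau}+k(k-1)(k-2)h_k=-2q\bar a^{k-1}+r_k,\qquad|r_k|\le C(\eta+q)\eta,
\end{equation}
with $C$ independent of $k$ and $a$.

\subsection{The area and the center of mass}
The coefficients $h_1$ and $h_2$ are not damped, but they are determined by the others. The domain $F(\D)$ has area $\pi$ and center of mass $0$, so that
\[
(1+h_1)^2+\sum_{k\ge2}k|h_k|^2=1,\qquad0=\int_\D F|F'|^2dA=\pi\bar h_2+O(\eta^2).
\]
Hence $|h_1|+|h_2|\le C\eta^2$. For small $\eta_0$ this gives
\begin{equation}\label{low}
\eta=\sup_{k\ge3}\jb k^3|h_k|.
\end{equation}

\subsection{The estimate of the total norm}
\begin{proposition}\label{prop:decay}
If $\epsilon_0$ is small, then for all $t<T$ we have $c(t)\in\Omega(t)$ and
\begin{equation}\label{decay}
\|h\|_{X^3}\le C\big(\epsilon e^{-\tau}+q|\gamma|^2\big)\le C\epsilon.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{scaled}, $q|\gamma|^2$ is a constant multiple of $R^{-5}$. Thus $e^\tau W$ is nondecreasing, and
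\begin{equation}\label{duh}
\int_0^\tau e^{-\lambda(\tau-s)}W(s)\,ds\le\frac{W(\tau)}{\lambda-1}\qquad\forall\,\lambda\ge6.
\end{equation}
By \eqref{agamma}, the right-hand side of \eqref{hk} is at most $CW\big(1+\epsilon\tn h_t+\epsilon\tn h_t^2\big)$. Duhamel's formula, \eqref{duh} with $\lambda=k(k-1)(k-2)$, and \eqref{low} then give
\[
\tn h_t\le C_1+C_1\epsilon\big(\tn h_t+\tn h_t^2\big),\qquad\tn h_0\le C_1.
\]
For small $\epsilon_0$, continuity in time yields $\tn h_t\le2C_1$. It follows that $\eta\le4C_1\epsilon\le\eta_0/2$ and $B(c,R/2)\subset\Omega(t)$. The conditions imposed at the start of this section therefore persist on all of $[0,T)$.
\end{proof}

\subsection{The estimate of the normal velocity}
For a disc that shrinks and translates according to \eqref{cons}, the function $v$ would be
\[
v_*=-\mu+2\mu\Re(\bar\gamma\zeta).
\]

\begin{lemma}\label{lem:vel}
If $\epsilon_0$ is small, then $\|v-v_*\|_{X^2}\le C\mu\,(q_0^{-1}e^{-\tau}+\epsilon)$ on $[0,T)$.
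\end{lemma}

\begin{proof}
Let $w=v-v_*$. We have $\hat v(0)=-\mu$, so that $\hat w(0)=0$ and $\mu\le\|v\|_{X^2}$. The identity $\int_\Gamma zV\,ds=0$ reads $\int(\gamma+\zeta+h)v\,d\theta=0$. This gives $|\hat w(\pm1)|\le C\epsilon\|v\|_{X^2}$.

For the remaining modes, we multiply \eqref{meq0} by $R^3$:
\[
m_\tau=-\tilde b\big(\tilde b(\tilde bv)_\theta\big)_\theta-\tilde\kappa^2\tilde bv+R^2\psi\tilde\kappa_\theta-2\mu\,\p_\tau\ell_a.
\]
By \eqref{expand} and \eqref{decay}, $\|\tilde b-1\|_{X^2}+\|\tilde\kappa-1\|_{X^1}\le C\epsilon$. By \eqref{PG}, $\|R^2\Phi\|_{H^1}\le C\|v\|_{X^2}$, and then \eqref{adot} gives $\mu|a_\tau|\le Cq\|v\|_{X^2}$. Using \eqref{Pa} and \eqref{prod}, we obtain
\[
m_\tau=-v_{\theta\theta}-v+\cR_1,\qquad\|\cR_1\|_{X^0}\le C\epsilon\|v\|_{X^2}.
\]
For $|k|\ge2$ we have $\hat w(k)=\hat v(k)=-|k|\hat m(k)$, so that
\[
\frac{d\hat w(k)}{d\tau}+|k|(k^2-1)\hat w(k)=-|k|\hat\cR_1(k).
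\]

Let $W_1=\|w(0)\|_{X^2}e^{-\tau}+\epsilon\mu$ and $Y=\sup_{[0,t]}\|w\|_{X^2}/W_1$. Then $\epsilon\|v\|_{X^2}\le(\epsilon Y+C)W_1$, and \eqref{duh} also holds for $W_1$. Hence $Y\le C+C\epsilon Y$, and $Y\le C$.

Finally, $|a(0)|\le\gamma_*+C\epsilon\le(1+\gamma_*)/2$ and $\|h(0)\|_{H^7}\le\epsilon$. Thus \eqref{v} gives $\|w(0)\|_{X^2}\le C(\epsilon/R_0+\mu)\le C\mu/q_0$.
\end{proof}

\section{Short-time estimates for domains of any shape}\label{sec:short}
Let $\Omega_0$ be a translate of a fixed smooth Jordan domain $\Omega$. We take a time-independent base point $\xi$, namely the corresponding translate of a fixed point of $\Omega$. Constants in this section depend on $\Omega$ and $\mu$, but not on the position of the sink. A subscript $0$ denotes an initial value.

\subsection{The equation for the displacement}
Since $(f-f_0)/(\zeta f_0')$ is holomorphic and is real at $\zeta=0$, there is a real function $y$ with
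\[
f=f_0+\zeta f_0'\,Sy.
\]
Put $\chi_0=1+\zeta f_0''/f_0'$ and $g=b^2v$. Then \eqref{PG} gives
\begin{equation}\label{yeq0}
y_t=g+\Re(\rho\,Sg),\qquad\rho\equiv\frac{f'}{f_0'}-1=S\Lambda y+\chi_0Sy.
\end{equation}

\begin{proposition}\label{prop:short}
There is $t_1>0$, independent of the position of the sink, such that the bounds \eqref{basic} hold for $t<\min(T,t_1)$. On this interval,
\begin{gather}
|f-f_0|\le Ct^{2/3},\qquad|f'-f_0'|\le Ct^{1/6}\qquad\text{on }\overline\D,\label{close}\\
y_t+b_0^3\Lambda^3y=-b_0^2(\Lambda\kappa_0+\mu P_a)+r,\qquad\|r\|_{X^0}\le Ct^{1/6}.\label{yeq}
\end{gather}
\end{proposition}

\begin{proof}
Suppose that $\xi\in\Omega(s)$ and $\|y\|_{X^3}+\|y_t\|_{X^0}\le N$ for $s\in[0,t]$. Then $|\hat y(l,t)|\le N\nu_l(t)$, and \eqref{nu} gives
\[
\|y\|_{H^2}+\|\rho\|_{H^1}\le C_Nt^{1/6},\qquad\|\rho\|_{X^2}\le C_N,\qquad|Sy|\le C_Nt^{2/3}.
\]
This proves \eqref{close}. For small $t$ it also shows that $f$ is uniformly bi-Lipschitz, that $\xi$ stays away from $\Gamma(t)$, and that $\|b-b_0\|_{H^1}\le C_Nt^{1/6}$.

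Since $u-u_0=\Re\log(1+\rho)$, we have
\[
\Lambda(u-u_0)=\Re\frac{\zeta\rho'}{1+\rho}=\Lambda^2y+\Lambda\Re(\chi_0Sy)-\Re\Big(\zeta\rho'\,\frac\rho{1+\rho}\Big).
\]
The last two terms are bounded in $X^1$ by $C_Nt^{1/6}$, by \eqref{prod2} and $H^2\subset X^2$. In particular $\|u\|_{X^2}\le C_N$. The identity $\kappa-\kappa_0=(b-b_0)(1+\Lambda u)+b_0\Lambda(u-u_0)$ and \eqref{prod2} now give
\[
\|\kappa-\kappa_0-b_0\Lambda^2y\|_{X^1}\le C_Nt^{1/6}.
\]
Moreover, $\|[\Lambda,b_0]\Lambda^2y\|_{X^0}\le C\|y\|_{X^2}$, because $b_0$ is smooth. Inserting these estimates into $g=-b^2(\Lambda\kappa+\mu P_a)$ and \eqref{yeq0}, and using \eqref{prod2} once more, we obtain \eqref{yeq} with a constant $C_N$.

By \eqref{Pa} and Lemma \ref{lem:lin}, $\|y\|_{X^3}+\|y_t\|_{X^0}\le C_0+C_Nt^{1/6}$, where $C_0$ does not depend on $N$. The same bound holds at $t=0$. We take $N=3C_0$, choose $t_1$ so small that $C_Nt_1^{1/6}\le C_0$, and conclude by continuity in time.
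\end{proof}

\subsection{The position of the sink}
Let $\zeta_0=e^{i\theta_0}$ be such that $f_0(\zeta_0)$ is a point of $\Gamma(0)$ nearest to the sink, and let $b_*=b_0(\zeta_0)$. Since $|f(\zeta_0,t)-f(a,t)|\le d_0+Ct^{2/3}$, we have
\begin{equation}\label{anear}
|a(t)-\zeta_0|\le C(d_0+t^{2/3}).
\end{equation}

\begin{lemma}\label{lem:pos}
For $t<\min(T,t_1)$,
\begin{equation}\label{pos}
\frac{1-\Re(a\bar\zeta_0)}{b_*}=d_0-\mu\varkappa t^{2/3}+O\big((d_0+t^{1/6})(d_0+t^{2/3})\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $|\hat P_a(l)-e^{-il\theta_0}|\le|l|\,|a-\zeta_0|$, and $b_0$ and $\kappa_0$ are smooth. The right-hand side $G$ of \eqref{yeq} therefore satisfies
\[
\hat G(l,s)=-\mu b_*^2e^{-il\theta_0}+O\big(\jb l^{-2}+\jb l|a(s)-\zeta_0|+s^{1/6}\big).
\]
Comparison with an integral shows that $\sum_le^{-sb_*^3|l|^3}=\frac23\varkappa b_*^{-1}s^{-1/3}+O(1)$. Hence Lemma \ref{lem:lin}, \eqref{nu} and \eqref{anear} give
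\begin{equation}\label{y0}
y(\theta_0,t)=-\mu\varkappa b_*t^{2/3}+O\big(t^{1/6}(d_0+t^{2/3})\big).
\end{equation}

Let $n_0=b_*\zeta_0f_0'(\zeta_0)$ be the initial normal at $f_0(\zeta_0)=d_0n_0$. By \eqref{close},
\[
0=f(a,t)=n_0\Big(d_0+\frac{Sy(\zeta_0,t)+a\bar\zeta_0-1}{b_*}\Big)+O\big(|a-\zeta_0|(t^{1/6}+|a-\zeta_0|)\big).
\]
We divide by $n_0$, take real parts, and use \eqref{anear} and \eqref{y0}.
\end{proof}

\section{Energy estimates for the renormalized curvature}\label{sec:energy}
In this section the shape of the domain and the size of $\mu$ are arbitrary.

\begin{proposition}\label{prop:energy}
If the basic assumption \eqref{basic} holds, then $m$ is bounded in $H^r$ on $[t_0,T)$ for every $r<5/2$, and the solution ends in a logarithmic contact.
\end{proposition}

\subsection{The estimate of the dyadic blocks}
Let $\varphi_j(k)=\varphi(2^{-j}k)$, $j\ge0$, be a smooth partition of unity on $\mathbb Z\setminus\{0\}$, with $\varphi$ even and supported in $\frac12\le|x|\le2$. Let $\Delta_j$ be the corresponding multipliers, and put $m_j=\Delta_jm$ and $B=b^3\ge1/C$. By \eqref{meq},
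\begin{equation}\label{mj}
\p_tm_j+B\Lambda^3m_j=G_j\equiv\Delta_j\cR-[\Delta_j,B]\Lambda^3m.
\end{equation}

We claim that
\[
|\varphi_j(k)-\varphi_j(l)|\,|l|^{3/4}\le C|k-l|^{3/4}.
\]
For $|l|\le2^{j+2}$, this follows from $|\varphi_j(k)-\varphi_j(l)|\le C\min(1,2^{-j}|k-l|)$. For $|l|>2^{j+2}$, the left-hand side vanishes unless $|k|\le|l|/2$, and then $|l|\le2|k-l|$.

By the claim and Young's convolution inequality,
\[
\|[\Delta_j,B]\Lambda^3m\|_{L^2}\le C\Big(\sum_k|k|^{3/4}|\hat B(k)|\Big)\|m\|_{H^{9/4}}\le C\|B\|_{X^2}\|m\|_{H^{9/4}}.
\]
Since $\|\Delta_j\cR\|_{L^2}\le C2^{j/2}\|\cR\|_{X^0}$, Lemma \ref{lem:R} gives
\[
\|G_j\|_{L^2}\le C2^{j/2}(1+\|m\|_{H^{9/4}}).
\]
Testing \eqref{mj} against $\Lambda^3m_j$, we find that
\[
\frac d{dt}\|\Lambda^{3/2}m_j\|_{L^2}^2+\frac{2^{3j}}C\|\Lambda^{3/2}m_j\|_{L^2}^2\le C2^j(1+\|m\|_{H^{9/4}})^2.
\]

Define $E(t)=\sup_{[t_0,t]}\sup_j2^{5j/2}\|m_j\|_{L^2}$, which is finite for $t<T$. Integrating the last inequality gives
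\[
E(t)\le C\Big(E(t_0)+1+\sup_{[t_0,t]}\|m\|_{H^{9/4}}\Big).
\]
For every $\lambda>0$ we have $\|m\|_{H^{9/4}}\le C_\lambda\|m\|_{L^2}+\lambda E$, and $\|m\|_{L^2}\le C$ by Lemma \ref{lem:R}. Choosing $\lambda$ small, we conclude that $E$ is bounded on $[t_0,T)$. Thus $m$ is bounded in $H^r$ for all $r<5/2$.

\subsection{The limit $t\to T$}
By Lemma \ref{lem:R}, $\Phi$ is now bounded. Hence $f_t$ and $\dot a$ are bounded. Since $f$ is bounded in $X^3$, it converges in $H^r$ for all $r<5/2$, and so in $C^{1,\alpha}$ for all $\alpha<1$. The limit is bi-Lipschitz by \eqref{basic}, and in particular $T<T_e$.

Multiplication by $B\in H^1$ is bounded on $H^{-3/4}$, so that \eqref{meq} bounds $m_t$ in $H^{-3/4}$. By interpolation, $m$ converges in $H^2$. Therefore $V=-b(\Lambda m+\mu)$ converges uniformly.

Suppose that $|a(T)|<1$. Then $\ell_a$ is bounded in every Sobolev space, and $\kappa$ is bounded in $H^{7/3}$. Starting from $u\in X^2\subset H^{4/3}$ and using $\Lambda u=\kappa e^u-1$ twice, we bound $u$ in $H^{10/3}$ and $f$ in $H^{13/3}$. Moving the base point to the sink composes $f$ with a compact family of automorphisms of $\D$, and this preserves the bounds. We have contradicted Lemma \ref{lem:local}. Hence $|a(T)|=1$ and $0\in\Gamma(T)$.

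Finally, $|1-\bar a\zeta|=|\zeta-a|$ on $\S$. At the point $z=f(\zeta,t)$ we therefore have
\[
\kappa-2\mu\log|z|=m+2\mu\log\frac{|\zeta-a|}{|f(\zeta,t)-f(a,t)|}.
\]
Both terms on the right are bounded. This is \eqref{law}, and Proposition \ref{prop:energy} is proved.\qed

\section{The breakdown of the Hele-Shaw flow with suction}\label{sec:proofs}
\subsection{Proof of Theorem \ref{thm1}}
If $T<T_e$, then $R$ is bounded below, and Proposition \ref{prop:decay} implies \eqref{basic}. By Proposition \ref{prop:energy}, the solution then ends in a logarithmic contact.

If $c_0=0$, contact is impossible, because $B(0,R/2)\subset\Omega(t)$. Hence $T=T_e$. If $c_0\ne0$, the bound $|\gamma|\le3/2$ and \eqref{scaled} keep $R$ away from zero. Hence $T<T_e$, and contact occurs.

At time $T$ we have $|a|=1$ and $\gamma=-a-h(a)$, so that $|\gamma(T)|=1+O(\eta(T))$. For small $\epsilon_0$ it follows that $(R(T)/R_0)^3=|\gamma(0)|/|\gamma(T)|\le(1+\gamma_*)/2$. Consequently
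\begin{equation}\label{tauT}
\tau(T)=\frac{1-R(T)/R_0}{q(T)}\ge\frac1{Cq(T)}\ge\frac1{Cq_0}.
\end{equation}
By \eqref{decay} and \eqref{tauT}, $\eta(T)\le Cq(T)$. Therefore $|c_0|R_0^2/R(T)^3=1+O(q(T))$, which is \eqref{area}.

By Lemma \ref{lem:vel} and \eqref{tauT}, $v=v_*+O(\epsilon\mu)$ at time $T$. At the contact point $\zeta=a(T)$ we have $v_*=-3\mu+O(\epsilon\mu)$, so that $V=-3\mu R^{-1}(1+O(\epsilon))$ there. The function $d(t)=\min_\S|f(\cdot,t)|$ is Lipschitz, and for almost every $t$ its derivative is the value of $V$ at a minimizer. The minimizers tend to $a(T)$, because $f$ is uniformly bi-Lipschitz, and $V$ converges uniformly. This proves \eqref{speed}.\qed

\subsection{Proof of Theorem \ref{thm2}}
Let $\epsilon_0$ correspond to $\gamma_*=1/2$, and choose $t_*<T_e$ with $2\pi\mu R(t_*)\le\epsilon_0/2$. The centered disc of radius $R(t)$ is a smooth solution on $[0,t_*]$.

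If $\epsilon_1$ is small, the initial conformal map based at the sink is close to $R_0\zeta$ in $H^7$. By Lemma \ref{lem:local} with $r=6$, the solution exists on $[0,t_*]$, with $\dev(\Omega(t_*))\le\epsilon_0/2$ and $|c(t_*)|\le R(t_*)/2$.

We now apply Theorem \ref{thm1} with initial time $t_*$. Since $cR^2$ is conserved, formula \eqref{area} is unchanged, and it shows that $R(T)=O(|c_0|^{1/3})$.\qed

\subsection{Proof of Theorem \ref{thm3}}
Decrease $t_1$ and choose $d_*$ so that the error in \eqref{pos} is at most $\frac12(d_0+\mu\varkappa t^{2/3})$. The left-hand side of \eqref{pos} is positive, and hence $\mu\varkappa t^{2/3}\le3d_0$ for all $t<\min(T,t_1)$. If $d_*$ is small, this forces $T<t_1$ and $T\le Cd_0^{3/2}$.

By Propositions \ref{prop:short} and \ref{prop:energy}, the solution ends in a logarithmic contact. At time $T$ we have $|a|=1$, so that $1-\Re(a\bar\zeta_0)=\frac12|a-\zeta_0|^2=O(d_0^2)$. Then \eqref{pos} gives $\mu\varkappa T^{2/3}=d_0(1+O(d_0^{1/4}))$. Returning to the original time variable gives the stated formula.\qed

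\subsection{Proof of Theorem \ref{thm4}}
Since $0\in\Omega(t)$, we have $|c(t)|\le\diam\Gamma(t)\le CR(t)$. By \eqref{cons} and $c_0\neq0$, $R$ is bounded below. By (F1), there is $r_0>0$ such that every $\Omega(t)$ contains a disc of radius $r_0$.

For part (2), choose times $t_j\to T$ at which $\int V_+\,ds$ is bounded, and take the centers of such discs as base points. By Lemma \ref{lem:ell}, the conformal maps are uniformly bi-Lipschitz and bounded in $X^3$. A subsequence converges in $C^{1,\alpha}$ for every $\alpha<1$.

For part (1), $\int|V|\,ds$ is bounded, so that the symmetric difference of $\Omega(t)$ and $\Omega(t_0)$ has area at most $C|t-t_0|$. Take $t_0$ near $T$ and a disc $B(\xi,r_0)\subset\Omega(t_0)$. If $\Gamma(t)$ met $B(\xi,r_0/2)$ for some $t\in(t_0,T)$, then by (F1) the set $B(\xi,r_0)\setminus\Omega(t)$ would contain a disc of radius $r_0/C$. This is impossible when $T-t_0$ is small.

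Thus $B(\xi,r_0/2)\subset\Omega(t)$ on $[t_0,T)$. Lemma \ref{lem:ell} gives \eqref{basic} with the fixed base point $\xi$, and Proposition \ref{prop:energy} completes the proof.\qed

\end{document}
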